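\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{rem}{Remark}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cork}{cork}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}

\title{Average Ranks over Multiquadratic Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

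\begin{document}
\begin{abstract}
Let $K/\QQ$ be a multiquadratic extension of degree $2^r$ in which at most $\kappa r$ primes ramify, where $\kappa<6/5$ is fixed. We show that, as $E$ varies over all elliptic curves over $\QQ$ (ordered by height), the average corank of the $2^\infty$-Selmer group of $E/K$ is $(\frac12+o(1))[K:\QQ]$ as $r\to\infty$. By the recent $2$-converse theorem the same holds for the rank of $E(K)$, as the minimalist conjecture predicts. The result applies to $\QQ(\sqrt{p_1},\dots,\sqrt{p_r})$ for every choice of distinct primes. We carry out all of the higher descents using only first moments of $2$-Selmer groups, by means of a Ramsey-theoretic result on principal minors of $2$-adic matrices.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns the rank of a typical elliptic curve over $\QQ$ after base change to a multiquadratic field. For a number field $K$, put
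\[R(K;X):=\frac{\sum_{E\in\cE(X)}\rk E(K)}{\#\cE(X)},\]
where $\cE(X)$ consists of the elliptic curves over $\QQ$ of height at most $X$. Let $R^+(K)$ and $R^-(K)$ be the upper and lower limits of $R(K;X)$ as $X\to\infty$.

If $K$ is multiquadratic, and $H_K\subseteq\QQ^\times/\QQ^{\times2}$ is the group of classes which become squares in $K$, then
\begin{equation}\label{eq:sum}
\rk E(K)=\sum_{d\in H_K}\rk E_d(\QQ),
\end{equation}
where $E_d$ is the quadratic twist. The minimalist conjecture therefore predicts that $R^\pm(K)=\frac12[K:\QQ]$. The averages of Bhargava--Shankar \cite{BS,BS5}, applied to each twist, give $R^+(K)\leq1.05[K:\QQ]$. Paterson \cite{Pat1} bounded the average dimension of $\Sel_2(E/K)$ from above and below using genus theory. His bounds show that this dimension grows with the number of ramified primes, even when the degree is fixed. In another direction, Park--Poonen--Voight--Wood \cite[\S12.4]{PPVW} found multiquadratic fields of every degree over which a positive proportion of curves have rank at least $[K:\QQ]$; see \cite{CLR} for more on rank growth in such fields.

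Here we obtain the predicted constant $\frac12$, asymptotically in the degree, for all multiquadratic fields which are not ramified at too many primes.

\subsection{Main Results}
Fix a real number $\kappa$ with $1<\kappa<6/5$.

\begin{definition}
A multiquadratic field $K$ of degree $2^r$ is \emph{admissible} if $\omega(\Delta_K)\leq\kappa r$.
\end{definition}

For large $r$ this includes $\QQ(\sqrt{p_1},\dots,\sqrt{p_r})$ for arbitrary distinct primes $p_i$, and the genus field of any quadratic field with $r$ ramified primes. Every multiquadratic field is contained in an admissible one.

\begin{theorem}\label{thm:main}
Let $\varepsilon>0$, and let $K$ be admissible, of sufficiently large degree in terms of $\varepsilon$ and $\kappa$.
\begin{enumerate}
\item For all large $X$, the average over $\cE(X)$ of the $\ZZ_2$-corank of $\Sel_{2^\infty}(E/K)$ is within $\varepsilon[K:\QQ]$ of $\frac12[K:\QQ]$.
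\item We have
\[\left(\tfrac12-\varepsilon\right)[K:\QQ]\leq R^-(K)\leq R^+(K)\leq\left(\tfrac12+\varepsilon\right)[K:\QQ].\]
\end{enumerate}
\end{theorem}

\begin{rem}
The lower bound in (2) uses the $2$-converse theorem of the recent preprint \cite{OAI}, recalled as Theorem~\ref{thm:converse}. So does the last sentence of Corollary~\ref{cor:everyK}. Nothing else in the article depends on it.
\end{rem}

Theorem~\ref{thm:main} follows from a statement about almost every individual curve. Write $\cork(E)$ for the $\ZZ_2$-corank of $\Sel_{2^\infty}(E/\QQ)$. Its parity is given by the root number \cite{Mon}, so $\cork(E)\leq1$ means that it is as small as the root number allows.

\begin{theorem}\label{thm:twists}
Let $\varepsilon>0$, and let $K$ be admissible, of sufficiently large degree in terms of $\varepsilon$ and $\kappa$. For all large $X$, all but $\varepsilon\#\cE(X)$ of the curves $E\in\cE(X)$ satisfy
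\[\left|\frac{\#\{d\in H_K:\cork(E_d)=j\}}{\#H_K}-\frac12\right|\leq\varepsilon\qquad\text{for }j=0\text{ and }j=1.\]
\end{theorem}

\begin{corollary}\label{cor:everyK}
Let $K$ be any multiquadratic field. The curves $E/\QQ$ with $\cork(E_d)\leq1$ for every $d\in H_K$ have positive lower density. For these curves $\rk E(K)=\operatorname{ord}_{s=1}L(E/K,s)$, and the Tate--Shafarevich group of $E/K$ is finite.
\end{corollary}

\begin{rem}
The closest earlier result is that of Smith \cite{Smi1,Smi2}: for a fixed curve $E$, half of the twists $E_d$ have corank $0$ and half have corank $1$ as $|d|\to\infty$. There the twisting primes are large compared with $E$, and the higher descents are controlled by equidistribution of Frobenius elements in governing fields attached to $E$. In Theorem~\ref{thm:twists} the twisting primes are arbitrary and are fixed before the height tends to infinity, and no such equidistribution is available.
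\end{rem}

\begin{rem}
We do not determine $R^\pm(K)$ exactly for any one field, and we give no explicit rate of convergence. The ramification hypothesis is used only in Lemma~\ref{lem:free}, and we do not know how to remove it.
\end{rem}

\subsection{Principal Minors of $2$-adic Matrices}
We bound $\cork(E_d)$ by the nullity of a principal submatrix of a $2$-adic matrix whose entries vary with $d$. We can control this matrix only modulo $2$. The following result shows that this is enough.

For a finite set $Q$, let $\cR_Q$ be the ring of functions on subsets $I\subseteq Q$ of the form
\begin{equation}\label{eq:ring}
I\longmapsto\sum_{J\subseteq I}2^{\#J}m_J\qquad(m_J\in\ZZ_2).
\end{equation}
It is the $\ZZ_2$-span of the characters $I\mapsto(-1)^{\#(I\cap J)}$. It is therefore the group ring over $\ZZ_2$ of an elementary abelian $2$-group, and is local with residue field $\FF_2$.

\begin{theorem}\label{thm:minors}
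Let $s\geq2$ and $\eta>0$. There exist
\begin{itemize}
\item disjoint finite sets $B$ and $Q$ with $\#B=s$,
\item an alternating matrix $\Xi$ over $\FF_2$, indexed by $B\cup Q$, with $\Xi[B]=0$, and
\item a probability measure $\mu$ on $\{I\subseteq Q:\nul\Xi[B\cup I]=s\}$,
\end{itemize}
such that every matrix $x$ over $\cR_Q$ which reduces to $\Xi$ satisfies
\[\mu\{I:\nul x(I)[B\cup I]\geq2\}\leq\eta.\]
\end{theorem}

The idea that higher descents vary polynomially across a cube of twists is Smith's, and Ramsey-type arguments already appear in his work. The new point is that a pattern modulo $2$ forces the required cancellation for \emph{every} lift $x$. We then find this pattern among the primes ramified in $K$, using the counts of Bhargava--Shankar in the form given by Paterson \cite{Pat2}. Our treatment of $2$-Selmer groups of twists follows Mazur--Rubin \cite{MR} and Klagsbrun--Mazur--Rubin \cite{KMR}. In particular, the use of primes at which twisting has no local effect comes from \cite{MR}.

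\subsection{Outline}
In Section~\ref{sec:reduction} we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:everyK} from Theorem~\ref{thm:twists}. Section~\ref{sec:minors} proves Theorem~\ref{thm:minors} and involves no arithmetic. Section~\ref{sec:local} studies the local conditions and constructs the matrices. Section~\ref{sec:average} averages over $E$ and proves Theorem~\ref{thm:twists}. A lemma on polynomials over $\FF_2$ is proved in Appendix~\ref{app}.

\subsection{Notation and Conventions}
Each $E/\QQ$ has a unique model $y^2=x^3+a_4x+a_6$ over $\ZZ$ such that no prime $p$ has $p^4\mid a_4$ and $p^6\mid a_6$. Its height is $\max\{4|a_4|^3,27a_6^2\}$, and we put $\Delta(E)=4a_4^3+27a_6^2$. We identify square classes with squarefree integers, and $E_d[2]$ with $E[2]$. The image of the Kummer map of $E_d$ at a place $v$ is $\mathcal S_v(E_d)\subseteq H^1(\QQ_v,E[2])$. We write $\Delta_K$ for the discriminant of $K$, $\omega(n)$ for the number of primes dividing $n$, and $\DD=\QQ_2/\ZZ_2$.

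For a square matrix $x$, we write $x_{JJ'}$ for the block with rows $J$ and columns $J'$, and $x[J]=x_{JJ}$. We write $\nul x$ for the dimension of the kernel, over $\QQ_2$ or $\FF_2$ as appropriate. The symbols $\PP$ and $\EE$ denote probability and expectation.

\section{Reduction to Coranks of Twists}\label{sec:reduction}

We begin by stating two known results. Following \cite{BS}, a family of elliptic curves defined by congruence conditions is \emph{large} if, for all large $p$, the condition at $p$ allows every curve with $p^2\nmid\Delta(E)$. The density of a large family is the product of its local densities \cite[\S3]{BS}.

\begin{theorem}[{\cite[Theorem 3.1]{BS}, \cite[\S5]{Pat2}}]\label{thm:BS}
Let $\cF$ be a large family and $S$ a finite nonempty set of square classes. Suppose that, for each place $v$, the index $i_v$ of $\bigcap_{d\in S}\mathcal S_v(E_d)$ in each of the groups $\mathcal S_v(E_d)$, $d\in S$, is independent of $E\in\cF$. Then the average size of $\bigcap_{d\in S}\Sel_2(E_d)$ over $\cF$ is $1+2\prod_vi_v^{-1}$.
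\end{theorem}

This is the case of Paterson's mass formula for $2$-Selmer bundles in which the local masses are constant. In particular $\#\Sel_2(E_d)$ has average $3$ for each $d$.

\begin{theorem}[\cite{OAI}]\label{thm:converse}
If $E/\QQ$ has $\cork(E)\leq1$, then its analytic and Mordell--Weil ranks equal $\cork(E)$, and its Tate--Shafarevich group is finite.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:twists}]
The Weil restriction of $E/K$ is isogenous to $\prod_{d\in H_K}E_d$, so \eqref{eq:sum} also holds for coranks. Choose $(E,d)$ uniformly from $\cE(X)\times H_K$. By Theorem~\ref{thm:twists}, the events $\cork(E_d)=0$ and $\cork(E_d)=1$ each have probability $\frac12+O(\varepsilon)$. We have $\cork(E_d)^2\leq2\#\Sel_2(E_d)$. So by Theorem~\ref{thm:BS} and Cauchy--Schwarz, the remaining pairs contribute $O(\sqrt\varepsilon)$ to the mean of $\cork(E_d)$. After shrinking $\varepsilon$, this gives (1) and the upper bound in (2). The lower bound follows by applying Theorem~\ref{thm:converse} to the twists of corank $1$.
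\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:everyK}, assuming Theorem~\ref{thm:twists}]
Let $K'\supseteq K$ be generated by $\sqrt{-1}$ and the square roots of all primes up to a large bound. Apply Theorem~\ref{thm:twists} to $K'$ with $\varepsilon=1/(4\#H_K)$. For large $X$, at least half of the $E\in\cE(X)$ then have corank at most $1$ on a whole coset $dH_K\subseteq H_{K'}$. The map $E\mapsto E_d$ is at most $\#H_{K'}$-to-one and multiplies heights by a bounded amount. As $\#\cE(X)\asymp X^{5/6}$, the first claim follows. The second follows from Theorem~\ref{thm:converse} and the isogeny above.
\end{proof}

\section{Principal Minors}\label{sec:minors}

In this section we prove Theorem~\ref{thm:minors}. Fix a set $B$ of size $s$, and an integer $h\geq2$ to be chosen at the end. We shall work modulo $2^h$.

\subsection{The Pattern}
\begin{definition}
A \emph{network} is a finite totally ordered set of vertices, partitioned into layers $1,2,3$, together with some arrows from layer $1$ to layer $2$ and from layer $2$ to layer $3$. Isomorphisms preserve the order, the layers and the arrows.

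Let $\Lambda$ be the network whose $i$th layer consists of $(i,1),\dots,(i,4)$, with the four arrows
\[(1,1)\to(2,1)\to(3,1),\qquad(1,2)\to(2,2),\qquad(2,3)\to(3,3).\]
Let $n\Lambda$ be the disjoint union of $n$ copies of $\Lambda$, ordered first by layer, then by copy, then by second coordinate.
\end{definition}

We use the Ramsey theorem for ordered structures in the following form.

\begin{theorem}[\cite{NR,AH}]\label{thm:ramsey}
Given integers $n,k,c$, there is a network $\Gamma$ with the following property. For any colouring with $c$ colours of the subsets of $\Gamma$ of size at most $k$, there is an induced copy of $n\Lambda$ in which isomorphic subsets of size at most $k$ have the same colour.
\end{theorem}

Let $\Gamma$ be a network and $m$ an integer, both to be chosen later. For each pair $w,w'\in\FF_2^B$, take $m$ copies of $\Gamma$, and call them the \emph{windows} with label $(w,w')$. Let $\cV$ be the disjoint union of all the windows, and put $Q=\{v^-,v^+:v\in\cV\}$. Let $\Xi$ be the alternating matrix on $B\cup Q$ whose only nonzero entries, up to symmetry, are as follows.
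\begin{itemize}
\item The entry at $(v^-,v^+)$ is $1$ for each vertex $v$.
\item The entry at $(v^+,z^-)$ is $1$ for each arrow $v\to z$.
\item In a window with label $(w,w')$, we have $\Xi_{B,v^-}=w$ for $v$ in layer $1$, and $\Xi_{B,v^+}=w'$ for $v$ in layer $3$.
\end{itemize}

Let $x$ be any matrix over $\cR_Q$ which reduces to $\Xi$. For $e\in\FF_2^{\cV}=\{0,1\}^{\cV}$, put $I(e)=\{v^\pm:e_v=1\}$. With $I=I(e)$ and $x$ evaluated at $I$, define
\[u(e):=x_{BB}-x_{BI}x_{II}^{-1}x_{IB}.\]

\begin{lemma}\label{lem:degree}
The matrix $x_{II}$ is invertible over $\ZZ_2$, so $u(e)$ has the same nullity as $x(I)[B\cup I]$, both over $\QQ_2$ and modulo $2$. The binary digits of the entries of $u(e)\bmod2^h$ are polynomials on $\FF_2^\cV$ whose degrees are bounded in terms of $h$ alone. The entries of $u(e)\bmod2$ have degree at most $3$ and vanish at $e=0$.
\end{lemma}
\begin{proof}
Let $Y$ be $x_{QQ}$ minus the permutation matrix which swaps each $v^-$ with $v^+$. Let $Z$ have entries $e_v$ at $(v^\pm,v^\mp)$ and $0$ elsewhere. Modulo $2$, the matrix $YZ$ sends the basis vector $v^-$ into the span of the $z^-$ in the next layer, and $v^+$ into the span of the $z^+$ in the previous layer. Hence $(YZ)^3\equiv0\pmod2$. It follows that $x_{II}$ is invertible, and that
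\[u(e)=x_{BB}-\sum_{j\geq0}(-1)^jx_{BQ}Z(YZ)^jx_{QB}.\]
This gives the last claim. Modulo $2^h$ only the terms with $j<3h$ survive, and by \eqref{eq:ring} the entries of $x$ are integer polynomials in $e$ of degree less than $h$. Each entry of $u$ is therefore congruent to a sum $n(e)$ of monomials of bounded degree, with repetitions allowed. By Lucas' theorem its $k$th digit is $\binom{n(e)}{2^k}\bmod2$. This is the elementary symmetric function of degree $2^k$ in those monomials.
\end{proof}

\subsection{Changing One Digit}
The next proposition is the main step. It changes a prescribed digit of $u$, at many points at once, without changing any lower digit.

\begin{proposition}\label{prop:move}
For each $c$ there is a choice of $\Gamma$, depending only on $s,h,c$, for which the following holds for all $m$ and $x$. Take a window with label $(w,w')$, a set $\mathcal A\subseteq\FF_2^\cV$ of at most $2^c$ points which vanish on that window, and an integer $0\leq k<h$. Let $y,y'\in\ZZ^B$ satisfy
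\begin{equation}\label{eq:dual}
w\cdot y\equiv w'\cdot y'\equiv1,\qquad w\cdot y'\equiv w'\cdot y\equiv0\pmod2.
\end{equation}
Then there is $e^*\in\FF_2^\cV$ such that, for every $e\in\mathcal A$,
\[u(e+e^*)\equiv u(e)\pmod{2^k},\qquad y'^T\big(u(e+e^*)-u(e)\big)y\equiv2^k\pmod{2^{k+1}}.\]
\end{proposition}

\begin{proof}
\textbf{Step 1: making the coefficients homogeneous.}
Identify the window with $\Gamma$. For $e\in\mathcal A$ and $S\subseteq\Gamma$, evaluate $x$ at $I(e+1_S)$ and take the Schur complement with respect to the indices $I(e)$. Keep only the rows and columns in $B\cup\{v^\pm:v\in\Gamma\}$. As $\cR_\Gamma$ is local, this defines a matrix $x^e$ over $\cR_\Gamma$. Since $\Xi$ joins no two windows, $x^e$ reduces to $\Xi$ outside the block $x^e_{BB}$. The matrix $u(e+1_S)$ is obtained from $x^e(S)$ by a further Schur complement, with respect to $\{v^\pm:v\in S\}$.

Expand each entry of $x^e$ as in \eqref{eq:ring}. Replace $m_J$ by its least nonnegative residue modulo $2^h$ if $\#J\leq h$, and by $0$ otherwise. This does not change $u$ modulo $2^h$.

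Colour each set $F\subseteq\Gamma$ of at most $h+2$ vertices by the list of the coefficients $m_J$ with $J\subseteq F$, for all $e\in\mathcal A$ and all entries with indices in $B\cup\{v^\pm:v\in F\}$. Here the vertices of $F$ are named by their position in the order. The number of colours depends only on $s,h,c$. By Theorem~\ref{thm:ramsey} we may choose $\Gamma$ so that there is always an induced copy of $2^h\Lambda$ on which isomorphic sets have the same colour. We call this property \emph{homogeneity}, and write $\Lambda_1,\dots,\Lambda_{2^h}$ for the copies of $\Lambda$.

Let $e^*$ be the indicator function of $\Lambda_1\cup\dots\cup\Lambda_{2^k}$. Fix $e\in\mathcal A$, and from now on write $x$ for $x^e$. For $\epsilon\in\{0,1\}^{2^h}$, let $U(\epsilon)$ be the Schur complement obtained by taking $S$ to be the union of the $\Lambda_i$ with $\epsilon_i=1$. By homogeneity, $U(\epsilon)$ depends only on $n=\sum\epsilon_i$. Hence
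\begin{equation}\label{eq:mahler}
U(\epsilon)=\sum_{j\geq0}\binom njC_j,
\end{equation}
where $C_j$ is the coefficient of $\epsilon_1\cdots\epsilon_j$ in the multilinear expansion of $U$.

\textbf{Step 2: $2^{j-1}$ divides $C_j$ for $j\geq1$.}
An entry of $x$ with an index in $\Lambda_i$ is used only when $\epsilon_i=1$, so we set $\epsilon_i=1$ in that entry. Expand the entry in the remaining variables, and consider the coefficient of $\prod_{l\in L}\epsilon_l$ for $L\neq\emptyset$. Modulo $2^{\#L+1}$ it equals $2^{\#L}\sum_Jm_J$, where $J$ runs over the sets consisting of one vertex from each $\Lambda_l$ with $l\in L$. By homogeneity, $m_J$ depends only on the layers of these vertices. Each layer of $\Lambda$ has four vertices, so the sum is even.

Every entry is therefore a constant plus twice an element of $\cR:=\cR_{\{1,\dots,2^h\}}$, and its nonconstant part is divisible by $4$. Let $Q'$ be the set of indices belonging to the $\Lambda_i$, and let $D_i$ be the constant part of the diagonal block of $\Lambda_i$. Each $D_i$ is invertible by Lemma~\ref{lem:degree}. We have $x_{Q'Q'}=\bigoplus_iD_i+2Y$ for a matrix $Y$ over $\cR$. With $Z=\bigoplus_i\epsilon_iD_i^{-1}$, we get
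\begin{equation}\label{eq:neumann}
U(\epsilon)=x_{BB}-\sum_{i\geq0}(-2)^ix_{BQ'}Z(YZ)^ix_{Q'B}.
\end{equation}
In the $i$th term the factors $Z$ supply at most $i+1$ variables, and each further variable costs a factor of $2$. So the coefficient of a product of $j$ distinct variables is divisible by $2^{j-1}$.

\textbf{Step 3: $y'^TC_1y$ is odd.}
For $v\in\Lambda$, let $\alpha(v)$ be the number of directed paths from layer $1$ to $v$, and $\beta(v)$ the number from $v$ to layer $3$, allowing paths of length zero. Layer by layer,
\[\alpha=(1,1,1,1),\ (1,1,0,0),\ (1,0,0,0),\qquad\beta=(1,0,0,0),\ (1,0,1,0),\ (1,1,1,1).\]
By \eqref{eq:dual}, the vector $x_{\Lambda_iB}\,y$ is congruent modulo $2$ to the sum of the $v^-$ in layer $1$. Hence $D_i^{-1}x_{\Lambda_iB}\,y\equiv\sum_v\alpha(v)v^+$. Likewise $y'^Tx_{B\Lambda_i}$ is the sum of the $v^+$ in layer $3$, and $y'^Tx_{B\Lambda_i}D_i^{-1}\equiv\sum_v\beta(v)v^-$. Thus $y'^TC_1y$ is congruent to the sum of $\alpha$ over layer $3$, which is $1$.

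\textbf{Step 4: $4$ divides $y'^TC_2y$.}
Modulo $4$, only the term $i=1$ of \eqref{eq:neumann} contributes to $C_2$. Writing $m_J(p,q)$ for the coefficients of the entry at $(p^-,q^+)$, we obtain
\[\tfrac12y'^TC_2y\equiv\sum_{p,q}\beta(p)\alpha(q)\Big(\tfrac12m_\emptyset(p,q)+\sum_{z\in\Lambda_1\cup\Lambda_2}m_{\{z\}}(p,q)\Big)\pmod2,\]
where $(p,q)$ runs over $(\Lambda_1\times\Lambda_2)\cup(\Lambda_2\times\Lambda_1)$.

Consider first the terms in which $z$ is absent or lies in the same copy as $p$. By homogeneity the coefficient depends only on the isomorphism type of the pair $(p,z)$, on the layer of $q$, and on which copy contains $p$. The sums of $\alpha$ over the three layers are $4,2,1$, so only the terms with $q$ in layer $3$ matter. If neither $p$ nor $z$ lies in layer $3$, then exchanging the two copies preserves the order on $\{p,q,z\}$, and these terms cancel in pairs. For each remaining type of $(p,z)$, the sum of $\beta(p)$ over the pairs of that type is even:
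\[\begin{array}{|l|c|}
\hline
\text{Type of }(p,z)&\sum\beta(p)\\
\hline
p\text{ in layer }3,\text{ with }z\text{ absent, or with }z=p&4\\
p\neq z\text{ both in layer }3,\text{ in a given order}&6\\
p\text{ in layer }3,\ z\text{ in layer }2,\text{ joined or not}&2\text{ or }14\\
p\text{ in layer }3,\ z\text{ in layer }1&16\\
z\text{ in layer }3,\ p\text{ in layer }2,\text{ joined or not}&2\text{ or }6\\
z\text{ in layer }3,\ p\text{ in layer }1&4\\
\hline
\end{array}\]
So these terms have even sum. The terms in which $z$ lies in the same copy as $q$ are handled in the same way, exchanging $p$ with $q$, $\alpha$ with $\beta$, and layer $3$ with layer $1$.

\textbf{Step 5: conclusion.}
Take $n=2^k$ in \eqref{eq:mahler}. For $1\leq j\leq2^k$, the $j$th term has valuation at least $k-v_2(j)+j-1$ by Step 2. This is $k$ for $j=1,2$, and exceeds $k$ for $j\geq3$. The first congruence follows, and the second follows from Steps 3 and 4.
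\end{proof}

\subsection{Proof of Theorem~\ref{thm:minors}}
Choose $h\geq(2s+1)2^{3s^2}/\eta$, and put $\eta'=2^{-hs^2}/h$. By Lemma~\ref{lem:degree}, $u\bmod2^h$ is determined by at most $D$ polynomials of degree at most $D$, where $D$ depends only on $s$ and $h$. Let $c=c(D,\eta')$ be as in Lemma~\ref{lem:sampling}, and then choose $\Gamma$ by Proposition~\ref{prop:move}. Finally choose $m$ so large that, for each label, uniformly random $g_1,\dots,g_c\in\FF_2^\cV$ all vanish on some window with that label with probability greater than $\frac12$. None of these choices depends on $x$.

Let $e$ be uniform in $\FF_2^\cV$. Let $j_k$ be the number of elementary divisors of $u(e)$ divisible by $2^k$, including those equal to zero. Then $s=j_0\geq j_1\geq\dots\geq\nul u(e)$, and $j_k$ depends only on $u(e)\bmod2^k$.

Fix $k<h$ and a residue class $\bar u$ modulo $2^k$ with $j_k\geq2$. By Smith normal form there are $y,y'\in\ZZ^B$, independent modulo $2$, with $\bar uy\equiv0$ and $y'^T\bar u\equiv0\pmod{2^k}$. Define
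\[f(e)=\begin{cases}(-1)^{y'^Tu(e)y/2^k}&\text{if }u(e)\equiv\bar u\pmod{2^k},\\0&\text{otherwise.}\end{cases}\]
If $f(e)=-1$, then $j_{k+1}<j_k$. Indeed, suppose that no elementary divisor has valuation exactly $k$, and work in bases which diagonalise $u(e)$. At an elementary divisor of valuation $i<k$, the coordinates of $y$ and $y'$ are divisible by $2^{k-i}$, so its contribution to $y'^Tu(e)y$ is divisible by $2^{2k-i}$. All contributions are therefore divisible by $2^{k+1}$.

We claim that $|\EE f|\leq\eta'$. Choose $(w,w')$ satisfying \eqref{eq:dual}. By the choice of $m$, there are $g_1,\dots,g_c$ which satisfy the conclusion of Lemma~\ref{lem:sampling} for $f$ and vanish on a window with label $(w,w')$. Let $\mathcal A$ be their span. Proposition~\ref{prop:move} gives $e^*$ with $f(e+e^*)=-f(e)$ for all $e\in\mathcal A$. The means of $f$ on $\mathcal A$ and on $e^*+\mathcal A$ are negatives of each other, and both lie within $\eta'$ of $\EE f$. This proves the claim.

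It follows that $\PP(u\equiv\bar u,\ j_{k+1}<j_k)\geq\frac12\PP(u\equiv\bar u)-\frac12\eta'$. Summing over $\bar u$ and $k$ gives
\[s\geq\sum_{k<h}\PP(j_{k+1}<j_k)\geq\frac h2\,\PP(\nul u\geq2)-\frac12,\]
so $\PP(\nul u\geq2)\leq2^{-3s^2}\eta$.

Let $\mu$ be the law of $I(e)$ conditioned on $u(e)\equiv0\pmod2$. This event depends only on $\Xi$, and says that $\nul\Xi[B\cup I(e)]=s$. Its indicator function $\prod_{i,j}(1+u_{ij})$ is a nonzero polynomial function of degree at most $3s^2$. By the minimum distance bound for Reed--Muller codes, the event has probability at least $2^{-3s^2}$. The theorem follows.\qed

\section{Local Conditions and Selmer Matrices}\label{sec:local}

For the rest of the article $K$ is admissible of degree $2^r$, and $H=H_K$. The notation $o(1)$ refers to letting first $X\to\infty$ and then $r\to\infty$, uniformly in $K$.

\subsection{Free Primes}
Twisting by one prime usually changes the local conditions at many other primes ramified in $K$. We first construct elements of $H$ which change exactly one local condition.

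Put $M=\sqrt r$, which we may assume exceeds $3$. Let $P$ be the set of primes $p>M$ dividing $\Delta_K$, and let $N=\#P$. Since $\omega(\Delta_K)\geq r-1$, we have $N\sim\omega(\Delta_K)$. The curves with $p^2\mid\Delta(E)$ for some $p>M$ have density $O(1/M)$, and we discard them. Each remaining curve determines a partition $\tau=(P_0,P_1,P_*)$ of $P$. For $i=0,1$, the set $P_i$ consists of the primes $p\nmid\Delta(E)$ modulo which $x^3+a_4x+a_6$ has exactly $i$ roots, and $P_*$ is the rest.

The remaining curves with a given partition $\tau$ form a large family $\cF_\tau$. As $X\to\infty$, the primes of $P$ fall independently into $P_0,P_1,P_*$ with probabilities $\frac13,\frac12,\frac16$, each up to $O(1/M)$; see \cite[\S5.1]{Pat1} for the count of cubics. Put
\[\Sigma=\{\infty\}\cup\{p\leq M\}\cup P_*.\]

\begin{definition}
A prime $q\in P_1$ is \emph{free} if there is $\delta_q\in H$, equal to $q$ times a product of primes in $P_0$, which is a square at every place of $\Sigma$. Let $U$ be the set of free primes. For each $\tau$ we fix a choice of the $\delta_q$, and for $I\subseteq U$ we put $\delta_I=\prod_{q\in I}\delta_q$.
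\end{definition}

\begin{lemma}\label{lem:free}
With probability $1-o(1)$, we have $P_0\neq\emptyset$ and $\#U\gg_\kappa N$.
\end{lemma}
\begin{proof}
The first claim is clear. Condition on $P_*$; we may assume that $\#P_*=(\frac16+o(1))N$. Let $\mathcal G\supseteq H$ be the group of square classes generated by $-1$ and the primes dividing $\Delta_K$. For $p\in P\setminus P_*$, let $\mathbf v(p)$ be the image of $p$ in
\[\mathcal G/H\times\prod_{v\in\Sigma}\QQ_v^\times/\QQ_v^{\times2}.\]
A prime $q\in P_1$ is free if $\mathbf v(q)$ lies in the span of $\mathbf v(P_0)$. The components of $\mathbf v(p)$ at $P_*$ are classes of units, so all of these vectors lie in a space of dimension
\[n\leq\omega(\Delta_K)+1-r+\#P_*+O(M)\leq\left(\tfrac76-\tfrac1\kappa+o(1)\right)N.\]

Now reveal, in increasing order of $p\in P\setminus P_*$, whether $p$ lies in $P_0$. Each does so with probability $\frac25+o(1)$, independently of the past. Call $p$ \emph{new} if $\mathbf v(p)$ is not in the span of the vectors of the earlier primes of $P_0$, and \emph{old} otherwise. This is determined by the past. By Chebyshev's inequality for martingales, with probability $1-o(1)$ a proportion $\frac25$ of the new primes and of the old primes lie in $P_0$, up to $o(N)$ primes. At most $n$ new primes lie in $P_0$, so at most $\frac52n+o(N)$ primes are new. The number of old primes is therefore at least
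\[\tfrac56N-\tfrac52n-o(N)\geq\tfrac52\left(\tfrac1\kappa-\tfrac56\right)N-o(N).\]
Up to $o(N)$, three fifths of these lie in $P_1$, and those are free.
\end{proof}

From now on we consider only partitions $\tau$ satisfying the conclusion of Lemma~\ref{lem:free}, and curves $E\in\cF_\tau$. Since $P_0\neq\emptyset$, some $\gamma_0\in\Gal(\overline\QQ/\QQ)$ acts on $E[2]$ with order $3$. In particular $E(\QQ)[2]=0$.

\subsection{The Matrix Modulo $2$}
Each $H^1(\QQ_v,E[2])$ carries a quadratic form which refines the local Tate pairing. The Kummer image is Lagrangian, and the local forms sum to zero on global classes \cite[\S4]{PR}. The forms are unchanged by quadratic twisting \cite[\S5]{KMR}.

\begin{lemma}\label{lem:toggle}
Let $d\in H$ and $q\in U$. Then $\mathcal S_v(E_d)=\mathcal S_v(E_{d\delta_q})$ for $v\neq q$. At $q$, these groups are the two isotropic lines of the hyperbolic plane $H^1(\QQ_q,E[2])$.
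\end{lemma}
\begin{proof}
At $v\in\Sigma$ the two curves are isomorphic, and at $v\in P_0$ the local cohomology vanishes. At $v\in P_1$ it has dimension $2$. Unramified twists give the unramified line, and ramified twists give a different isotropic line \cite[Lemma 2.11]{MR}. A hyperbolic plane has only two isotropic lines, and $q$ is the only prime of $P_1$ dividing $\delta_q$. At every other place both twists are unramified and $E$ has reduction type $I_0$ or $I_1$, so the images agree \cite[Lemma 2.10]{MR}.
\end{proof}

Fix $d\in H$. For $q\in U$, let $t_q,f_q:H^1(\QQ_q,E[2])\to\FF_2$ be the linear forms with kernels $\mathcal S_q(E_d)$ and $\mathcal S_q(E_{d\delta_q})$ respectively. The quadratic form at $q$ is $t_qf_q$. For $V\subseteq U$, let $\Sel^V\subseteq H^1(\QQ,E[2])$ be the group defined by the conditions $\mathcal S_v(E_d)$ at all $v\notin V$. By Poitou--Tate duality, the image of
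\begin{equation}\label{eq:loc}
(t_q,f_q)_{q\in V}:\Sel^V\longrightarrow(\FF_2^2)^V
\end{equation}
is Lagrangian for $\sum t_qf_q$. Replacing $d$ by $d\delta_I$ with $I\subseteq V$ leaves $\Sel^V$ unchanged, and exchanges $t_q$ with $f_q$ for $q\in I$.

Taking $V=\{q\}$ shows that the dimensions of $\Sel_2(E_d)$ and $\Sel_2(E_{d\delta_q})$ differ by one. Since $E(\QQ)[2]=0$ and the Cassels--Tate pairing is alternating, $\cork(E_d)\equiv\dim\Sel_2(E_d)\pmod2$. Hence
\begin{equation}\label{eq:parity}
\cork(E_d)\text{ is even for exactly half of the }d\in H.
\end{equation}

Suppose that $B\subseteq U$ is such that the $f_b$, $b\in B$, form a basis of the dual of $\Sel_2(E_d)$. We call such a set a \emph{frame}. For $Q\subseteq U\setminus B$, define maps $y,y^*:\Sel^{B\cup Q}\to\FF_2^{B\cup Q}$ by
\[y=\big((f_b)_{b\in B},(t_q)_{q\in Q}\big),\qquad y^*=\big((t_b)_{b\in B},(f_q)_{q\in Q}\big).\]
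The image of $\Sel_2(E_d)$ in $(\FF_2^2)^B$ is already Lagrangian, so $\Sel^B=\Sel_2(E_d)$. Therefore $y$ is injective, and it is bijective because the image of \eqref{eq:loc} has dimension $\#V$. Thus $y^*=\Xi y$ for an alternating matrix $\Xi$ with $\Xi[B]=0$. We call $\Xi$ the \emph{Selmer matrix} of $(E,d)$ on $B\cup Q$. It is a principal submatrix of the Selmer matrix on $U$. For $I\subseteq Q$, the map $y$ identifies $\Sel_2(E_{d\delta_I})$ with the kernel of $\Xi[B\cup I]$.

\subsection{The $2$-adic Matrix}
We now lift $\Xi$. To do so, we express the local condition at a prime $q\in P_1$ as a single equation with coefficients in a group ring.

Let $T=T_2E$, which is unramified at $q$. Choose an arithmetic Frobenius element $\sigma$ at $q$, and an inertia element $\iota$ which generates tame inertia. On $T$ we have $\sigma^2=a\sigma-q$ with $a$ even. As $\sigma$ has order $2$ on $E[2]$, there is a basis $e_1$, $e_2=\sigma e_1$ of $T$. Let $R$ be a $\ZZ_2$-algebra and $\mathcal N$ a discrete torsion $R$-module. Let the Galois group act on $T\otimes\mathcal N$, with the action twisted by a character $\rho$ with values in $R^\times$ and $\rho^2=1$. Put $z=\rho(\sigma)$. For a cocycle $\xi$, write $\xi(\sigma)=(s_1,s_2)$ and $\xi(\iota)=(u_1,u_2)$ in our basis, and define
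\[\lambda_q^{\rm nr}(\xi)=u_2,\qquad\lambda_q^{\rm ram}(\xi)=s_1+zs_2+\left(\frac a2-z\frac{q+1}2\right)u_2.\]

\begin{lemma}\label{lem:equation}
Let $R=\ZZ_2$ and $\mathcal N=\DD$. If $\rho$ is unramified (resp.\ ramified) at $q$, then $\xi$ is trivial in $H^1(\QQ_q,T\otimes\DD)$ if and only if $\lambda_q^{\rm nr}(\xi)=0$ (resp.\ $\lambda_q^{\rm ram}(\xi)=0$).
\end{lemma}
\begin{proof}
In both cases $\xi$ vanishes on wild inertia. In the unramified case, the tame relation gives $z\sigma\xi(\iota)=q\xi(\iota)$, whose first coordinate says that $u_1=-zu_2$. So $u_2=0$ if and only if $\xi$ vanishes on inertia. This is equivalent to triviality, since $z\sigma-1$ is surjective on $T\otimes\DD$.

In the ramified case $\iota$ acts as $-1$. The coboundary of $(n_1,n_2)$ has $u_2=-2n_2$ and $s_1+zs_2=(a-z(q+1))n_2$, so $\lambda_q^{\rm ram}$ kills coboundaries. By divisibility we may therefore assume that $\xi(\iota)=0$. Then $\xi(\sigma)\in E[2]$, and $\xi$ is trivial if and only if $\xi(\sigma)\in(\sigma-1)E[2]$. This says that $s_1+s_2=0$.
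\end{proof}

On cocycles with values in $E[2]$, the two formulas do not depend on $\rho$. For $q\in U$, Lemma~\ref{lem:equation} shows that there they equal $t_q$ and $f_q$, in an order determined by whether $q\mid d$. We use them to define $t_q$ and $f_q$, and hence $y$ and $y^*$, for general $\mathcal N$.

\begin{proposition}\label{prop:lift}
Let $B$ be a frame for $(E,d)$, and let $\Xi$ be the Selmer matrix on $B\cup Q$. There is a matrix $x$ over $\cR_Q$, reducing to $\Xi$, such that for every $I\subseteq Q$
\[\cork(E_{d\delta_I})\leq\nul x(I)[B\cup I].\]
\end{proposition}
\begin{proof}
Let $G$ be the Galois group of $\QQ(\sqrt{\delta_q}:q\in Q)$, and let $R=\ZZ_2[G]$, with maximal ideal $\mathfrak m$. Evaluation at the characters $\chi_I$ attached to the $\delta_I$ identifies $R$ with $\cR_Q$. Let $\rho$ be the product of the quadratic character of $d$ and the natural map to $G\subseteq R^\times$. Let $\mathcal N$ be the module of functions $G\to\DD$, which is the Pontryagin dual of $R$. It contains the submodules $\mathcal N_I=\chi_I\cdot\DD$. We have $T\otimes\mathcal N_I\cong E_{d\delta_I}[2^\infty]$, and $\mathcal N[\mathfrak m]=\mathcal N_I[2]$ for every $I$.

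The operator $\rho(\gamma_0)\gamma_0-1$ is invertible on $T\otimes R$, because it is so modulo $\mathfrak m$. Hence, for any submodule $\mathcal N'\subseteq\mathcal N$, each class in $H^1(\QQ,T\otimes\mathcal N')$ has a unique cocycle which vanishes at $\gamma_0$.

Let $\mathcal Z$ be the $R$-module of cocycles $\xi$ with values in $T\otimes\mathcal N$ which vanish at $\gamma_0$ and satisfy the conditions below. Here $\xi_g$ denotes the coordinate of $\xi$ at $g\in G$. It is a cocycle with values in $E_d[2^\infty]$ on any subgroup with trivial image in $G$.
\begin{enumerate}
\item For $v\in\Sigma$, each $\xi_g$ restricts to a class in the image of $E_d(\QQ_v)\otimes\DD$.
\item For $v\in P_1\setminus(B\cup Q)$ dividing $d$, we have $\lambda_v^{\rm ram}(\xi)=0$.
\item For $v\notin\Sigma\cup P_0\cup B\cup Q$ not dividing $d$, each $\xi_g$ is a coboundary on the inertia group at $v$.
\end{enumerate}

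For cocycles with values in $T\otimes\mathcal N_I$, these are exactly the Selmer conditions for $E_{d\delta_I}$ at the places outside $B\cup Q$. For (1) this is clear, and for (2) it is Lemma~\ref{lem:equation}. In (3) the reduction type is $I_0$ or $I_1$, so the inertia invariants of $E_{d\delta_I}[2^\infty]$ are divisible. Their Frobenius invariants are finite, so unramified classes are trivial. At $P_0$ the local cohomology vanishes. In particular, $\mathcal Z[\mathfrak m]=\Sel^{B\cup Q}$.

The $R$-linear map $y:\mathcal Z\to\mathcal N^{B\cup Q}$ is thus injective on $\mathcal Z[\mathfrak m]$. Every element of $\mathcal Z$ is killed by a power of $\mathfrak m$, so $y$ is injective. By Pontryagin duality, the coordinates of $y$ generate $\Hom_R(\mathcal Z,\mathcal N)$. Hence $y^*=xy$ for some matrix $x$ over $R$. Restricting to $\mathcal Z[\mathfrak m]$ shows that $x$ reduces to $\Xi$.

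Finally, an element of $\Sel_{2^\infty}(E_{d\delta_I})$ gives $\xi\in\mathcal Z$ with values in $T\otimes\mathcal N_I$. By Lemma~\ref{lem:equation}, we have $f_q(\xi)=0$ for $q\in I$, and $t_q(\xi)=0$ for the other $q\in B\cup Q$. So $y(\xi)$ is supported on $B\cup I$, and $y^*(\xi)$ vanishes there. Thus $y$ embeds this Selmer group in the kernel of $x(I)[B\cup I]$ on $\DD^{B\cup I}$.
\end{proof}

\section{Averaging over Elliptic Curves}\label{sec:average}

Choose $E$ uniformly from the curves of $\cE(X)$ which we have not discarded, and $d$ uniformly from $H$. We show that the Selmer matrix is usually quasirandom, in the sense of \cite{CGW}, so that it contains the pattern of Theorem~\ref{thm:minors} with the expected frequency.

\subsection{Quasirandomness}
For $\xi\in H^1(\QQ,E[2])$, put $b(\xi)=\EE_{q\in U}(-1)^{f_q(\xi)}$. Define the nonnegative quantities
\[\Theta_1=\sum_{0\neq\xi\in\Sel_2(E_d)}b(\xi)^4,\qquad\Theta_2=\EE_{q\neq q'\in U}\sum_{\substack{\xi\in\Sel^{\{q,q'\}}\\t_q(\xi)=t_{q'}(\xi)=1}}b(\xi)^2.\]
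A class in the second sum may have $t_q=f_q=1$. It then lies in the Selmer group of no twist, and is not counted by Theorem~\ref{thm:BS}. We reach such classes by Poisson summation.

\begin{lemma}\label{lem:theta}
Both $\Theta_1$ and $\Theta_2$ have mean $o(1)$.
\end{lemma}
\begin{proof}
For functions $F_1,\dots,F_4$ on $\FF_2^2$, define the symmetric multilinear form
\[\langle F_1F_2F_3F_4\rangle=\EE_{q_1,\dots,q_4}\sum_{\xi\in\Sel^{\{q_1,\dots,q_4\}}}\ \prod_{i=1}^4F_i\big(t_{q_i}(\xi),f_{q_i}(\xi)\big),\]
where the average is over distinct free primes. Consider the functions
\[\psi=1_{t=0}(-1)^f,\qquad\phi=1_{t=1},\qquad\theta=1_{t=1}(-1)^f.\]
The image of \eqref{eq:loc} is Lagrangian. So the form is unchanged if we multiply all four functions by $(-1)^{tf}$, or apply to all four the Fourier transform
\[\widehat F(t,f)=\tfrac12\sum_{t',f'}(-1)^{tf'+t'f}F(t',f').\]
The first operation fixes $\psi$ and exchanges $\phi$ and $\theta$. The second fixes $\theta$ and exchanges $\psi$ and $\phi$. The form is therefore invariant under all permutations of $\{\psi,\phi,\theta\}$.

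Put $\zeta=\phi+\theta=2\cdot1_{(t,f)=(1,0)}$. Expanding gives $\langle\psi^3\zeta\rangle=2\langle\psi^3\phi\rangle$ and $\langle\zeta^4\rangle=2\langle\psi^4\rangle+8\langle\psi^3\phi\rangle+6\langle\phi^2\psi^2\rangle$. Hence
\begin{equation}\label{eq:identity}
6\langle\phi^2\psi^2\rangle=\langle\zeta^4\rangle-4\langle\psi^3\zeta\rangle-2\langle\psi^4\rangle.
\end{equation}
The right side involves only Selmer elements of twists.

Fix $\tau$ and $d'\in H$. For $J\subseteq U$, apply Theorem~\ref{thm:BS} to $\cF_\tau$ and $\{d'\delta_I:I\subseteq J\}$. By Lemma~\ref{lem:toggle}, on average $2^{1-\#J}$ nonzero elements of $\Sel_2(E_{d'})$ are locally trivial at all primes of $J$. By inclusion--exclusion, each of the $16$ possible localisations at $q_1,\dots,q_4$ is attained by $\frac18$ nonzero elements on average.

Taking $d'$ to be $d$, $d\delta_{q_4}$ and $d\delta_{q_1}\cdots\delta_{q_4}$, we find that $\langle\psi^4\rangle$, $\langle\psi^3\zeta\rangle$ and $\langle\zeta^4\rangle$ have averages $1$, $0$ and $2$ over $\cF_\tau$. By \eqref{eq:identity}, $\langle\phi^2\psi^2\rangle$ has average $0$. Allowing repeated primes shows that $\Theta_1$ and $\Theta_2$ differ from $\langle\psi^4\rangle-1$ and $\langle\phi^2\psi^2\rangle$ respectively by $O(\#\Sel_2(E_d)/\#U)$. This error has mean $o(1)$ by Theorem~\ref{thm:BS} and Lemma~\ref{lem:free}.
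\end{proof}

Let $V$ be a fixed finite set. Given $(E,d)$, choose a uniformly random injection of $V$ into $U$. The resulting \emph{configuration} is the pair consisting of the dimension of the kernel of \eqref{eq:loc} and its image in $(\FF_2^2)^V$. If $V=B\sqcup Q$, and $\Xi$ is alternating with $\Xi[B]=0$, let $\cC_\Xi$ be the configuration with trivial kernel and image $\{y^*=\Xi y\}$. It occurs exactly when $B$ is a frame and $\Xi$ is the Selmer matrix on $V$.

\begin{proposition}\label{prop:patterns}
For each $s$ and $V$ there is a probability measure $\nu$ on configurations with the following properties.
\begin{enumerate}
\item Let $\mathcal W$ be any event which depends only on $(E,d)$ and implies that $\dim\Sel_2(E_d)=s$. Then for every configuration $\cC$,
\[\PP(\mathcal W\text{ and }\cC\text{ occur})=\nu(\cC)\PP(\mathcal W)+o(1).\]
\item If $V=B\sqcup Q$ with $\#B=s$, then $\nu(\cC_\Xi)>0$ for every $\Xi$ as above.
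\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:theta} and Markov's inequality, it suffices to consider pairs $(E,d)$ with $\dim\Sel_2(E_d)=s$ and $\Theta_1,\Theta_2=o(1)$. Then no nonzero Selmer element is killed by all the $f_q$, so there is a frame $B'$. Let $\Xi'$ be the corresponding Selmer matrix on $U$. For $q,z\in U\setminus B'$, put $\pi(q)=\Xi'_{B'q}\in\FF_2^s$ and $A(q,z)=(-1)^{\Xi'_{qz}}$.

The Selmer element with coordinates $w\in\FF_2^{B'}$ has $f_q=w\cdot\pi(q)$. So $\Theta_1=o(1)$ says that $\pi$ is asymptotically equidistributed.

The classes in the definition of $\Theta_2$ exist only when $\pi(q)=\pi(q')$. They are then indexed by $w\in\FF_2^{B'}$, and have $f_z=\Xi'_{qz}+\Xi'_{q'z}+w\cdot\pi(z)$. Parseval's identity in $w$ gives
\[\Theta_2=2^s\sum_{c,c'\in\FF_2^s}\big\|A\cdot1_{\pi(q)=c,\ \pi(z)=c'}\big\|_\square^4+o(1),\]
where $\|F\|_\square^4=\EE_{q,q'}(\EE_zF(q,z)F(q',z))^2$ defines the box norm. Hence $\|A\|_\square=o(1)$. By Cauchy--Schwarz, $\EE_{q,z}A(q,z)F(q)F'(z)=o(1)$ uniformly for functions $F,F'$ bounded by $1$.

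It follows that $\Xi'[B'\cup V]$ is asymptotically uniform among the alternating matrices whose $B'$ block is zero. Indeed, a nontrivial character which involves only the $\pi(q)$ has mean $o(1)$ by equidistribution of $\pi$. One which involves an entry between two elements of $V$ has mean $o(1)$ by the last estimate, after fixing the other elements.

The configuration is a function of this matrix. Namely, $\Sel^V$ consists of the $(w,t)\in\FF_2^{B'}\times\FF_2^V$ with $\Xi'_{B'V}t=0$, and on it $f=\Xi'_{VB'}w+\Xi'_{VV}t$. Let $\nu$ be the image of the uniform measure under this function. This proves (1). For (2), identify $B'$ with $B$ as an index set. The configuration $\cC_\Xi$ arises from the matrix with $\Xi'_{B'B}$ equal to the identity, $\Xi'_{B'Q}=\Xi_{BQ}$, $\Xi'_{BV}=0$ and $\Xi'_{QQ}=\Xi_{QQ}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:twists}}
By Lemma~\ref{lem:free}, \eqref{eq:parity} and Markov's inequality, it suffices to show that $\PP(\cork(E_d)\geq2)=o(1)$. By Theorem~\ref{thm:BS}, the probability that $\dim\Sel_2(E_d)\geq s_0$ is at most $3\cdot2^{-s_0}+o(1)$. So it is enough to fix $s\geq2$, put
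\[p_s=\PP\big(\dim\Sel_2(E_d)=s\big),\qquad\beta_s=\PP\big(\dim\Sel_2(E_d)=s,\ \cork(E_d)\geq2\big),\]
and show that $\beta_s=o(1)$.

Let $\eta>0$, and take $B,Q,\Xi,\mu$ from Theorem~\ref{thm:minors}. Embed $V=B\cup Q$ at random in $U$, and let $\cC=\cC_\Xi$. For $I$ in the support of $\mu$, let $\cC_I$ be obtained from $\cC$ by exchanging $t_q$ and $f_q$ for $q\in I$. Then $\cC$ occurs for $d$ if and only if $\cC_I$ occurs for $d\delta_I$. Since $\nul\Xi[B\cup I]=s$, each of these configurations forces the corresponding $2$-Selmer group to have dimension $s$.

For fixed $E$ and a fixed embedding, multiplication by $\delta_I$ preserves the uniform measure on $H$. Therefore $\PP(\cC_I)=\PP(\cC)$, and
\[\PP\big(\cC_I,\ \cork(E_d)\geq2\big)=\PP\big(\cC,\ \cork(E_{d\delta_I})\geq2\big).\]
By Proposition~\ref{prop:patterns}, the first equality gives $(\nu(\cC_I)-\nu(\cC))p_s=o(1)$, and the left side of the second is $\nu(\cC_I)\beta_s+o(1)$. As $\beta_s\leq p_s$, we conclude that
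\[\nu(\cC)\beta_s=\PP\big(\cC,\ \cork(E_{d\delta_I})\geq2\big)+o(1).\]

Now average over $I$ with respect to $\mu$. Whenever $\cC$ occurs, Proposition~\ref{prop:lift} and Theorem~\ref{thm:minors} show that the sets $I$ with $\cork(E_{d\delta_I})\geq2$ have measure at most $\eta$. Hence
\[\nu(\cC)\beta_s\leq\eta\,\PP(\cC)+o(1)\leq\eta\,\nu(\cC)+o(1).\]
The number $\nu(\cC)$ is positive and depends only on $s$ and $\eta$, so $\beta_s\leq\eta+o(1)$. Since $\eta$ was arbitrary, $\beta_s=o(1)$.\qed

\appendix
\section{A Sampling Lemma for Polynomials}\label{app}

The lemma below says that a random subspace of bounded dimension computes the mean of a polynomial function on \emph{every} coset. We deduce it from the regularity lemma for polynomials.

A nonclassical polynomial of degree at most $j$ is a map $\FF_2^n\to\mathbb R/\ZZ$ whose $(j+1)$-fold additive differences vanish. Write $\mathbf e(t)=\exp(2\pi it)$, and $\|\cdot\|_{U^j}$ for the Gowers norm.

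\begin{theorem}[{\cite{TZ}, \cite[\S2]{BFHHL}}]\label{thm:regular}
For each $D$ and each function $\vartheta:\ZZ_{\geq0}\to(0,1)$ there is $C$ with the following property. Any $D$ polynomials of degree at most $D$ on $\FF_2^n$ are functions of $t\leq C$ nonclassical polynomials $P_1,\dots,P_t$, of degree at most $D$ and with values in $2^{-D}\ZZ/\ZZ$, such that every nonconstant integer combination $F$ of the $P_i$ satisfies $\|\mathbf e(F)\|_{U^{\deg F}}\leq\vartheta(t)$.
\end{theorem}

\begin{lemma}\label{lem:sampling}
For each $D$ and $\eta>0$ there is $c=c(D,\eta)$ with the following property. Let $f:\FF_2^n\to[-1,1]$ be a function of at most $D$ polynomials of degree at most $D$. Choose $g_1,\dots,g_c\in\FF_2^n$ uniformly and independently. With probability at least $\frac12$, the mean of $f$ on every coset of their span is within $\eta$ of $\EE f$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:regular}, with $\vartheta$ to be chosen below. Fourier expansion on $(2^{-D}\ZZ/\ZZ)^t$ gives $f=a_0+\sum_Fa_F\mathbf e(F)$. Here $|a_F|\leq1$, and the sum has at most $2^{Dt}$ terms, each with $F$ a nonconstant combination of the $P_i$.

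Let $F$ have degree $j$. For $y\in\FF_2^n$, let $N_F(g)$ be the $U^j$ norm of the function $\omega\mapsto\mathbf e(F(y+\sum_i\omega_ig_i))$ on $\FF_2^c$. It bounds the absolute value of the mean of $\mathbf e(F)$ on the coset through $y$. It does not depend on $y$, because $j$-fold differences of $F$ are constant. Now $j$ random vectors in $\FF_2^c$ are dependent with probability at most $2^{j-c}$, and independent ones map to independent uniform vectors of $\FF_2^n$. Hence $\EE_gN_F(g)^{2^j}\leq\vartheta(t)+2^{D-c}$, and so
\[\EE_g\sum_FN_F(g)\leq2^{Dt}\big(\vartheta(t)+2^{D-c}\big)^{2^{-D}}.\]
Choose first $\vartheta$, and then $c$, so that the right side is at most $\eta/4$ for all $t\leq C$. By Markov's inequality, with probability at least $\frac12$ every coset mean is within $\eta/2$ of $a_0$. Their average $\EE f$ is then also within $\eta/2$ of $a_0$, and the lemma follows.
\end{proof}

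\end{document}
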